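# Algebraic relations between values of E-functions in several variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Siegel–Shidlovskii–Beukers theorem for E-functions in any number of variables. Given finitely many such functions, affine space splits into finitely many algebraic strata. On each stratum, all algebraic relations between the values at an algebraic point come from relations between the functions and exponentials of algebraic functions. As applications, we compute the transcendence degree of the values exactly, and we show that the algebraic points at which an E-function takes an algebraic value form an algebraic variety.

---

Let $\alpha_1,\dots,\alpha_n$ be algebraic numbers. By the Lindemann–Weierstrass theorem, the transcendence degree of $e^{\alpha_1},\dots,e^{\alpha_n}$ is the dimension of the $\mathbb Q$-vector space spanned by the $\alpha_i$. Siegel introduced E-functions to carry results of this kind over to solutions of other differential equations. In one variable, the qualitative theory is complete. Let $f=(f_1,\dots,f_r)$ be E-functions satisfying a system $f'=Af$, and let $\alpha\neq0$ be an algebraic number which is not a pole of $A$. The Siegel–Shidlovskii theorem [Sh] says that the numbers $f_i(\alpha)$ have the same transcendence degree as the functions $f_i$. Beukers [Be] showed that every relation between the numbers lifts to a relation between the functions. See [An3] and [AF2] for other proofs.

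Siegel's definition makes sense in several variables. An *E-function* on $\mathbb A^n$ is a series
$$f(z)=\sum_{\nu\in\mathbb N^n}c_\nu\,\frac{z^\nu}{\nu_1!\cdots\nu_n!},\qquad c_\nu\in\overline{\mathbb Q},$$
with the following two properties. Its partial derivatives span a finite dimensional vector space over $\overline{\mathbb Q}(z)$. For some $C>0$ and all $m$, the $c_\nu$ with $|\nu|\le m$ have conjugates of modulus at most $C^{m+1}$ and a common denominator at most $C^{m+1}$. Examples include the confluent Lauricella series $\Phi_2$ with rational parameters, and the constant term of $\exp(\sum z_iM_i)$ for Laurent monomials $M_i$. We consider the following problem: *describe the algebraic relations between $f_1(\alpha),\dots,f_r(\alpha)$, for all $\alpha\in\overline{\mathbb Q}{}^n$, by a finite amount of functional data.*

For Mahler functions in several variables, lifting theorems are due to Adamczewski and Faverjon [AF1] and to Brechler [Br]. For E-functions we know of no general result. There are results for families whose Galois groups can be computed [BBH], [Ka], and Delaygue [De] studied the linear relations between values of functions of one variable at several points.

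One can always restrict to the line through $0$ and $\alpha$ and apply the Siegel–Shidlovskii theorem there. It remains to find the lines on which new functional relations appear. The example of $e^{z_1},e^{z_2}$ shows that these lines can be Zariski dense and that the new relations have unbounded degree. The specialization theorems of Hrushovski [Hr] and of Feng and Wibmer [FW] provide lines with no new relation. However, they require a finitely generated group of functions to specialize injectively. This condition may fail at every point over a given number field, and it gives no information where it fails.

We show that *the exponential function is the only source of this difficulty*. Put
$$\mathbf L=\overline{\mathbb Q}\,(e^\beta:\beta\in\overline{\mathbb Q})\subset\mathbb C .$$

**Theorem 1.** *Let $f=(f_1,\dots,f_r)$ be E-functions on $\mathbb A^n$, and let $V\subset\mathbb A^n$ be an irreducible closed subvariety over $\overline{\mathbb Q}$. There are a smooth irreducible affine variety $X$, an étale morphism $p:X\to V$, and $\mathbb Q$-linearly independent functions $b_1,\dots,b_k\in\mathcal O(X)$ with the following property. Let*
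$$I\subset\mathcal O(X)[W_1^{\pm1},\dots,W_k^{\pm1},Y_1,\dots,Y_r]$$
*be the ideal of relations between the holomorphic functions $e^{b_j}$ and $f_i\circ p$. For every $x\in X(\overline{\mathbb Q})$, with image $\alpha=p(x)$, the ideal of relations over $\mathbf L$ between $f_1(\alpha),\dots,f_r(\alpha)$ is generated by the polynomials $P(x,e^{b(x)},Y)$, $P\in I$.*

The image of $p$ is a dense open subset of $V$, and the theorem applies again to the components of its complement. Finitely many such data therefore account for all algebraic points of $\mathbb A^n$. In particular, $\alpha\mapsto\operatorname{trdeg}_{\mathbf L}\mathbf L(f(\alpha))$ is a constructible function. We do not address the effective computation of the strata.

We give two applications. The first extends the Hermite–Lindemann theorem. For $n=1$ it is the finiteness of the exceptional set studied in [AR].

**Theorem 2.** *Let $f$ be an E-function on $\mathbb A^n$. The set of $\alpha\in\overline{\mathbb Q}{}^n$ such that $f(\alpha)\in\overline{\mathbb Q}$ is Zariski closed. On each of its irreducible components, $f$ is an algebraic function.*

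The second computes the transcendence degree over $\overline{\mathbb Q}$. For a subspace $B'$ of $B=\bigoplus\mathbb Qb_j$, let $\delta(B')$ be the transcendence degree of the $f_i\circ p$ over $\overline{\mathbb Q}(X)(e^b:b\in B')$. Put $B'(x)=\{b(x):b\in B'\}$.

**Theorem 3.** *In Theorem 1, one can choose $X$ and a finite set $\mathscr B$ of subspaces of $B$ so that, for every $x\in X(\overline{\mathbb Q})$ with image $\alpha$,*
$$\operatorname{trdeg}_{\overline{\mathbb Q}}\overline{\mathbb Q}(f(\alpha))=\min_{B'\in\mathscr B}\big(\delta(B')+\dim_{\mathbb Q}B'(x)\big).$$

When $V=\mathbb A^n$ and $f$ satisfies a first order linear system, a single subspace is enough (4.4.1). The formula then has the Lindemann–Weierstrass theorem and the Siegel–Shidlovskii theorem as its two extreme cases, and it tells exactly when the exceptional points are Zariski dense.

Let us describe the proof. The restrictions of the $f_i$ to the lines through the origin satisfy differential equations that vary isomonodromically. Using André's theory of E-operators, we arrange that these equations have only two singular points: a regular one at $0$, and one with exponential parts $a_i(s)t$ at infinity. Here $s$ is the parameter of the line. We call this a *family of exponential type*. We call it *separated* if each function $a_i-a_j-a_k+a_l$ vanishes identically or nowhere, which can be achieved by removing a hypersurface. The Galois group over $\mathbb C(t)$ may still jump on a dense set of parameters, but the jumps disappear over the field of exponentials.

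**Theorem 4.** *In a separated family of exponential type, the differential Galois group over $\mathbb C(t,e^{ct}:c\in\mathbb C)$ is independent of the parameter, up to conjugation.*

The proof combines Ramis's density theorem with the observation behind Gabber's torus trick [Ka, Ch. 1]. To pass from transcendence degrees to ideals we use integrality of fibers, as André does in [An3]. Theorem 3 needs in addition the weak Zilber–Pink theorem for tori.

## 1. Generalities on E-functions

### 1.1.

Varieties are defined over $\overline{\mathbb Q}\subset\mathbb C$. The letter $S$ denotes a smooth irreducible affine variety, and $K$ its function field. To *refine* $S$ is to replace it by another such variety which is étale over it. This allows us to shrink $S$ and to replace $K$ by a finite extension.

A point $s_0\in S(\mathbb C)$ is *generic* if it defines an embedding $K\subset\mathbb C$. The fields $K((t))$ and $\mathbb C$ are then linearly disjoint over $K$. The same holds for $\overline{\mathbb Q}((t))$ and $\mathbb C$ over $\overline{\mathbb Q}$.

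An E-function $f$ on $\mathbb A^n$ is entire, and its derivatives are E-functions. It generates a holonomic module over the Weyl algebra, and holonomicity is stable under inverse image [HTT, Ch. 3]. Together with the multinomial formula, this shows that $f(t\alpha)$ is an E-function of $t$ for every $\alpha\in\overline{\mathbb Q}{}^n$.

### 1.2. Recollection on the case of one variable

Let $h=(h_1,\dots,h_N)$ be E-functions of $t$ with $h'=Ah$, where $A\in M_N(\overline{\mathbb Q}(t))$. Let $\tau\in\overline{\mathbb Q}{}^*$ not be a pole of $A$. We use the following results.

- **(E1)** [Sh] The transcendence degree of $h(\tau)$ over $\overline{\mathbb Q}$ equals that of $h$ over $\overline{\mathbb Q}(t)$.
- **(E2)** [Be] If the $h_i$ are linearly independent over $\overline{\mathbb Q}(t)$, then the $h_i(\tau)$ are linearly independent over $\overline{\mathbb Q}$.
- **(E3)** [Be] If the quotient of an E-function by a polynomial in $\overline{\mathbb Q}[t]$ is entire, then it is an E-function.
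- **(E4)** [An1, §4] The differential module generated by an E-function is regular at $0$ and has a basis of meromorphic solutions at each point of $\mathbb C^*$. Its exponential parts at infinity are of the form $ct$.

The properties in (E4) pass to direct sums and to quotients.

### 1.3. Formal solutions with parameters

Let $dY=\Omega Y$ be an integrable system of rank $N$, where $\Omega$ is a matrix of rational $1$-forms on $S\times\mathbb P^1$. The Levelt–Turrittin decomposition exists with parameters on a dense Zariski open subset of the polar divisor [Ma], [An2].

Explicitly, the following holds after refining $S$. The poles lie on disjoint sections $t=t_j(s)$, among which we count $0$ and $\infty$. For each section there are a root $u$ of the local parameter ($t-t_j$ or $1/t$) and a diagonal matrix $Q$ with entries in $u^{-1}\mathcal O(S)[u^{-1}]$. Every point of $S(\mathbb C)$ has a neighbourhood $\Delta$ over which the system has a formal fundamental matrix
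$$\widehat F(s,u)\,u^Ce^{Q},\qquad \widehat F\in \mathrm{GL}_N\big(\mathcal O(\Delta)((u))\big),\tag{1.3.1}$$
where $C$ is constant and commutes with $Q$. Distinct entries of $Q$ stay distinct at every $s$. No root of the local parameter is needed if none occurs in $Q$.

**Definition 1.3.2.** The system is a *family of exponential type* if it has no pole on $S\times\mathbb G_m$, if (1.3.1) holds with $Q=0$ along $t=0$, and if it holds with $u=1/t$ and $Q=t\operatorname{diag}(a_1,\dots,a_N)$ along $t=\infty$. It is *separated* if each function $a_i-a_j-a_k+a_l$ on $S$ is zero or invertible.

### 1.4. Restriction to lines

We take the data of Theorem 1. The case $V=\{0\}$ is trivial, so we may choose a linear form $\ell$ which does not vanish identically on $V$. Let $Z$ be the closure of the image of $V\setminus\{\ell=0\}$ under $z\mapsto z/\ell(z)$. Choose an étale morphism $\varphi:S\to Z$, and put
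$$\pi:S\times\mathbb A^1\to\mathbb A^n,\qquad \pi(s,t)=t\varphi(s).$$
The rest of this section proves the following.

**Proposition 1.4.1.** *After refining $S$, there is a separated family of exponential type with a solution $h=(h_1,\dots,h_N)$, holomorphic on $S(\mathbb C)\times\mathbb C$, such that:*

1. *the Taylor coefficients of $h$ with respect to $t$ lie in $\mathcal O(S)$;*
2. *the $h_j(s,\cdot)$ are E-functions for every $s\in S(\overline{\mathbb Q})$;*
3. *each $f_i\circ\pi$ is a linear combination of the $h_j$ over $\mathcal O(S\times\mathbb G_m)$.*

Let $M\subset K((t))$ be the $K(t)$-span of $1$ and of all the $(\partial^\nu f_i)\circ\pi$. It is a quotient of the generic fiber of the inverse image of a holonomic module, so it has finite dimension $N$. Choose a basis $g=(g_1,\dots,g_N)$ among these generators. By the chain rule, $g$ satisfies a system $dg=\Omega g$. The system is integrable because the $g_i$ are linearly independent. We refine $S$ as in 1.3.

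### 1.5. Linear independence on enough lines

To apply (E4), we need algebraic parameters at which the $g_i$ remain linearly independent. We find them with Fuchs's relation, in the manner of [BB].

**Lemma 1.5.1.** *The set $\Sigma$ of $s\in S(\overline{\mathbb Q})$ such that the $g_i(s,\cdot)$ are linearly independent over $\mathbb C(t)$ is Zariski dense.*

*Proof.* Choose a nonempty open set $\Delta$ over which (1.3.1) holds along every section. Let $s\in\Delta$, and suppose that the space $R\subset\mathbb C(t)^N$ of linear relations between the $g_i(s,\cdot)$ has dimension $\rho>0$. Let $w$ be a Plücker vector of $R$ whose entries are coprime polynomials. We bound $\deg w$ independently of $s$.

The space $R$ is stable under the dual connection. Hence there is a rational form $\omega$ such that $w\exp\int\omega$ solves the $\rho$-th exterior power of the dual system. Since $w$ vanishes nowhere on $\mathbb C$, the form $\omega$ is holomorphic away from the $t_j(s)$.

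At $t_j(s)$, this exterior power again has a formal fundamental matrix of the form (1.3.1). The matrix $C$ does not depend on $s\in\Delta$, and the pole orders of $\widehat F^{\pm1}$ are bounded independently of $s$. The vector $\tilde w=\widehat F^{-1}w$ satisfies
$$d\tilde w=\Big(dQ+C\frac{du}u-\omega\Big)\tilde w .$$
Project onto an eigenspace of $Q$ on which $\tilde w$ has a coordinate of minimal order, and compare lowest terms. We find that $\operatorname{ord}_u\tilde w+\operatorname{Res}_{u=0}\omega$ is an eigenvalue of $C$. Thus
$$\operatorname{Res}_{t_j(s)}\omega=-\operatorname{ord}_{t_j(s)}w+O(1).$$
The order of $w$ is $0$ at finite points and $-\deg w$ at infinity. The residue theorem gives $\deg w\le D$, with $D$ independent of $s\in\Delta$.

Contracting $w$ with $\rho-1$ coordinate covectors, we obtain a nonzero polynomial relation of degree at most $D$ between the $g_i(s,\cdot)$. The existence of such a relation is a rank condition on a matrix with entries in $\mathcal O(S)$, formed from Taylor coefficients. It defines a Zariski closed subset of $S$. This subset is proper, because the $g_i$ are linearly independent over $K(t)$. All algebraic points of $\Delta$ outside it belong to $\Sigma$. ∎

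### 1.6. Proof of Proposition 1.4.1

For $s\in\Sigma$, the differential module defined by the system on $\{s\}\times\mathbb P^1$ is the span of the E-functions $g_i(s,\cdot)$. It therefore has the properties listed in (E4). Since $\Sigma$ is dense, $Q=0$ along the finite sections, and $Q=t\operatorname{diag}(a_i)$ along $t=\infty$. The monodromy around a section $t_j\ne0,\infty$ is trivial for $s\in\Sigma$. By integrability it is trivial for every $s$.

At a generic point $s_0$, all singularities in $\mathbb C^*$ are thus apparent, and a gauge transformation in $\mathrm{GL}_N(\mathbb C(t))$ removes them. By the Nullstellensatz, such a transformation exists over a finite extension of $K$. After refining $S$, we obtain a basis $h$ of $M$ with
$$\partial_th=Ah,\qquad A\in M_N(K[t^{\pm1}]).$$
Let $\partial$ be a derivation of $K$ over $\overline{\mathbb Q}$, and write $\partial h=A_\partial h$. Then $\partial_tA_\partial=\partial A+[A,A_\partial]$. Comparing pole orders shows that $A_\partial$ also has entries in $K[t^{\pm1}]$. After shrinking $S$, the vector $h$ solves a separated family of exponential type.

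There is a monic $q\in\mathcal O(S)[t]$ such that the $qh_j$ are combinations of the $g_i$ over $\mathcal O(S)[t]$. Multiplying $h$ by a power of $t$ and shrinking $S$, we may assume that $q(s,0)$ is invertible. Then $h$ is holomorphic near $t=0$, and (1) holds. It is holomorphic elsewhere, being a meromorphic solution of a system without poles. Assertion (2) follows from (E3).

Finally, write $f_i\circ\pi=\sum c_jh_j$ with $c_j\in K(t)$. After refining $S$, the finite poles of the $c_j$ lie in $K$. Suppose that one of them, $\tau$, is nonzero. Since $f_i\circ\pi$ is holomorphic, the leading coefficients of the $c_j$ at $\tau$ give a nontrivial linear relation between the $h_j(s,\tau(s))$ for general $s$. For general $s\in\Sigma$ this contradicts (E2). Hence $c_j\in K[t^{\pm1}]$, and (3) holds after shrinking $S$. ∎

## 2. Stokes matrices and Galois groups

In this section we fix a separated family of exponential type, and we put $a=\operatorname{diag}(a_1,\dots,a_N)$.

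### 2.1. Recollection on Stokes matrices

A direction $\theta\in\mathbb R$ is *singular* for $s$ if $(a_i(s)-a_j(s))e^{\sqrt{-1}\theta}$ is a negative real number for some $i,j$. The Stokes matrix of such a direction is unipotent, and its nonzero off-diagonal entries occur only at these pairs $(i,j)$.

Fix $s_1\in S(\mathbb C)$ and a formal fundamental matrix $\widehat F\,t^Ce^{at}$ near $s_1$. Let $\theta$ be nonsingular for $s_1$. For $s$ near $s_1$, summation in the direction $\theta$ gives a fundamental matrix
$$Y_\theta=F_\theta\,t^Ce^{at},$$
where $F_\theta$ is asymptotic to $\widehat F$ on a sector of opening greater than $\pi$. By Sibuya's theorem with parameters, $F_\theta$ is holomorphic in $s$ and the expansion is locally uniform; see [Si] and [Sa, II.5–6].

The matrix $Y_\theta$ satisfies the whole integrable system. Indeed, the error in an equation in the direction of $S$ satisfies the same equation in $t$ as $F_\theta$. It is asymptotic to $0$ on a sector of opening greater than $\pi$, so it vanishes.

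Choose directions $\theta_0<\dots<\theta_m=\theta_0+2\pi$, nonsingular for $s_1$, with $\theta_j-\theta_{j-1}<\pi$. On a small ball $\Delta$ around $s_1$ we have
$$Y_{\theta_j}=Y_{\theta_{j-1}}S_j,$$
where *the matrices $S_j$ do not depend on $s\in\Delta$*. For each $s$, the matrix $S_j$ is the ordered product of the Stokes matrices of the singular directions between $\theta_{j-1}$ and $\theta_j$. It is unipotent, since these directions span an angle less than $\pi$. The formal monodromy $\gamma=e^{2\pi\sqrt{-1}C}$ is also independent of $s$.

### 2.2. The exponential torus

Let $T$ be the torus of matrices $\operatorname{diag}(\chi(a_i))$, where $\chi$ runs through the homomorphisms from $\sum\mathbb Za_i\subset\mathcal O(S)$ to $\mathbb C^*$. Define $T_s\subset T$ in the same way from $\sum\mathbb Za_i(s)\subset\mathbb C$. Both tori commute with $\gamma$.

Let $G$ be the algebraic group generated by $\gamma$ and the $T$-conjugates of the $S_j$. Let $G_s$ be the algebraic group generated by $\gamma$ and their $T_s$-conjugates.

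**Lemma 2.2.1.** *For every $s\in\Delta$, we have $G_s=G$, and this group contains all the Stokes matrices at $s$.*

*Proof.* The torus $T$ acts on the $(i,j)$ entry of a matrix with weight $a_i-a_j$, and $T_s$ acts with weight $a_i(s)-a_j(s)$. As the family is separated, the two tori have the same weight spaces in $M_N(\mathbb C)$. The Lie algebra of $G_s$ is stable under $T_s$, so it is stable under $T$. It contains the nilpotent matrices $\log S_j$, and hence their $T$-conjugates. Exponentiating gives $G_s=G$.

Write $S_j=u_1\cdots u_l$ as an ordered product of Stokes matrices at $s$. The differences $a_i(s)-a_{i'}(s)$ occurring in one factor lie on a single ray of $\mathbb C$. These rays are distinct, and they are ordered inside a sector of opening less than $\pi$. Choose $c\in\mathbb C$ so that $\operatorname{Re}(c\,\cdot)$ vanishes on the first ray and is negative on the others. For $x\in\mathbb R$, the matrix
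$$D_x=\operatorname{diag}\big(\exp(x\operatorname{Re}(c\,a_i(s)))\big)$$
belongs to $T_s$, and $D_xS_jD_x^{-1}\to u_1$ as $x\to+\infty$. Hence $u_1\in G_s$. We repeat the argument with $u_2\cdots u_l$. ∎

### 2.3. Proof of Theorem 4

Let $s\in\Delta$, and let $\Lambda\subset\mathbb C$ be a finitely generated subgroup containing the $a_i(s)$. Put
$$F_\Lambda=\mathbb C(t,e^{ct}:c\in\Lambda).$$
Consider the direct sum of the system at $s$ and of the equations $y'=cy$, for $c$ in a basis of $\Lambda$. Its Galois group over $\mathbb C(t)$ equals its local Galois group at infinity. Indeed, an element of the Picard–Vessiot field fixed by the local group is single-valued and meromorphic at infinity. It is meromorphic at $0$ by regularity, so it is rational.

By Ramis's density theorem [PS, Th. 8.10], this group is generated, as an algebraic group, by the formal monodromy, the Stokes matrices and the exponential torus $\operatorname{Hom}(\Lambda,\mathbb C^*)$. The first two fix the functions $e^{ct}$. The torus acts faithfully on these functions, and it acts through $T_s$ on the solutions of the original system. By 2.2.1, the Galois group is therefore $G\rtimes\operatorname{Hom}(\Lambda,\mathbb C^*)$. It follows that
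$$\operatorname{Gal}\big(F_\Lambda(Y_{\theta_0}(s,\cdot))/F_\Lambda\big)=G.\tag{2.3.1}$$
The right-hand side depends neither on $\Lambda$ nor on $s\in\Delta$. Since $S(\mathbb C)$ is connected, Theorem 4 follows. ∎

**Corollary 2.3.2.** *Let $h$ be a single-valued holomorphic solution of the family on $S(\mathbb C)\times\mathbb C^*$. There is an integer $d$ with the following property. For all $s\in S(\mathbb C)$ and all $\Lambda$ as above, the field $F_\Lambda(h(s,\cdot))$ has transcendence degree $d$ over $F_\Lambda$, and $F_\Lambda$ is algebraically closed in it.*

*Proof.* Over $\Delta$ we have $h=Y_{\theta_0}v$ for a constant vector $v$. Under (2.3.1), the field $F_\Lambda(h(s,\cdot))$ corresponds to the stabilizer $G_v$. Its transcendence degree is $\dim G/G_v$. This number is locally constant in $s$, hence constant.

The monodromy $\gamma(S_1\cdots S_m)^{-1}$ fixes $v$. The $T$-conjugates of the $S_j$ are unipotent, so they lie in the identity component $G^\circ$. Hence $G^\circ G_v=G$. By the Galois correspondence, this is the last assertion. ∎

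## 3. Proof of Theorem 1

We take $S$ and $h$ as in 1.4.1, and $d$ as in 2.3.2. Let $\lambda_1,\dots,\lambda_k$ be a basis of any finitely generated subgroup of $\mathcal O(S)$ containing the $a_i$. Put $\mathbb T=\mathbb G_m^k$.

### 3.1. The variety of functional relations

Let
$$\mathcal V\subset S\times\mathbb G_m\times\mathbb T\times\mathbb A^N$$
be the Zariski closure over $\overline{\mathbb Q}$ of the graph of $(e^{\lambda t},h)$. Call a point of $S\times\mathbb G_m\times\mathbb T$ *good* if the fiber of $\mathcal V$ above it is geometrically integral of dimension $d$. The good points form a constructible set [EGA, §9].

**Lemma 3.1.1.** *After shrinking $S$, the point $(s,\tau,e^{\lambda(s)\tau})$ is good for all $s\in S(\mathbb C)$ and $\tau\in\mathbb C^*$.*

*Proof.* Let $s_0$ be generic. By 1.4.1(1) and linear disjointness, the fiber of $\mathcal V$ above $s_0$ is the spectrum of
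$$\mathbb C[t^{\pm1},e^{\pm\lambda(s_0)t},h(s_0,t)].$$
The functions $e^{\lambda_j(s_0)t}$ are algebraically independent over $\mathbb C(t)$. By 2.3.2, the generic point of $S\times\mathbb G_m\times\mathbb T$ is therefore good. Hence the bad points lie in the zero set of a nonzero Laurent polynomial
$$P=\sum_\mu c_\mu(s,t)W^\mu .$$
Shrink $S$ so that, for every $s$, the numbers $\langle\mu,\lambda(s)\rangle$ attached to the monomials of $P$ are distinct and some $c_\mu(s,\cdot)$ is nonzero. Then $P(s,t,e^{\lambda(s)t})$ is a nonzero function of $t$. For each $s$, the lemma thus holds for at least one $\tau$.

The ideal of $\mathcal V$ is stable under the vector field
$$\partial_t+\sum_j\lambda_jW_j\partial_{W_j}+\sum_i(AY)_i\,\partial_{Y_i}.$$
The local flow of this field preserves $\mathcal V$ and is linear in $Y$. It identifies the fibers above $(s,\tau,e^{\lambda(s)\tau})$, for nearby values of $\tau$, by linear automorphisms of $\mathbb C^N$. Since $\mathbb C^*$ is connected, the lemma holds for every $\tau$. ∎

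**Lemma 3.1.2.** *Let $s\in S(\overline{\mathbb Q})$ and $\tau\in\overline{\mathbb Q}{}^*$. Then $h(s,\tau)$ is a generic point, over $\mathbf L$, of the fiber of $\mathcal V$ above $(s,\tau,e^{\lambda(s)\tau})$.*

*Proof.* Let $c_1,\dots,c_m$ be a basis of a finitely generated subgroup $\Lambda\subset\overline{\mathbb Q}$ containing the $a_i(s)$. The E-functions $h_j(s,t)$ and $e^{c_it}$ satisfy a system with no pole in $\mathbb C^*$. By 2.3.2, their transcendence degree over $\overline{\mathbb Q}(t)$ is $d+m$.

By (E1) and the Lindemann–Weierstrass theorem, $h(s,\tau)$ has transcendence degree $d$ over $\overline{\mathbb Q}(e^{c_1\tau},\dots,e^{c_m\tau})$. These fields exhaust $\mathbf L$ as $\Lambda$ grows. So $h(s,\tau)$ has transcendence degree $d$ over $\mathbf L$, and we conclude by 3.1.1. ∎

### 3.2. Passage to the subvariety $V$

The inverse image of $V$ in $S\times\mathbb G_m$ is $S\times_Z(V\setminus\{\ell=0\})$. It is nonempty and étale over $V$. Let $X$ be a smooth irreducible affine open subset of it. Let $p$ be the restriction of $\pi$ to $X$, and let $b_j$ be the restriction of $\lambda_jt$. Since $X$ dominates $S$, the $b_j$ are linearly independent over $\mathbb Q$. For $x\in X(\overline{\mathbb Q})$, put
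$$u_x=(x,e^{b(x)})\in(X\times\mathbb T)(\mathbf L).$$

**Lemma 3.2.1.** *Let $U\subset X\times\mathbb T$ be a dense open subset defined over $\overline{\mathbb Q}$. After shrinking $X$, we have $u_x\in U$ for every $x\in X(\overline{\mathbb Q})$.*

*Proof.* Let $\sum c_\mu W^\mu$ be a nonzero Laurent polynomial vanishing outside $U$. Shrink $X$ so that one $c_\mu$ is invertible and the functions $\langle\mu,b\rangle$ occurring here take distinct values everywhere. Then $\sum c_\mu(x)e^{\langle\mu,b(x)\rangle}\neq0$ by the Lindemann–Weierstrass theorem. ∎

In particular, the points $u_x$ are Zariski dense in $X\times\mathbb T$. They are good by 3.1.1, so the generic point $\eta$ of $X\times\mathbb T$ is good.

By 1.4.1(3), there is a linear map $\psi:\mathbb A^N_X\to\mathbb A^r_X$ sending $h$ to $f\circ p$. Let
$$\mathcal W\subset X\times\mathbb T\times\mathbb A^r$$
be the closure of $\psi(\mathcal V_\eta)$. It is integral, and its fiber above $\eta$ is geometrically integral. By [EGA, §9], there is a dense open subset $U\subset X\times\mathbb T$ such that, for $u\in U$, the fiber $\mathcal W_u$ is geometrically integral of the generic dimension and $\psi$ maps $\mathcal V_u$ dominantly to it.

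Shrink $X$ as in 3.2.1. By 3.1.2, for every $x\in X(\overline{\mathbb Q})$,
$$f(p(x))\text{ is a generic point over }\mathbf L\text{ of the integral scheme }\mathcal W_{u_x}.\tag{3.2.2}$$
The relations over $\mathbf L$ between the $f_i(p(x))$ are therefore generated by the specializations at $u_x$ of the ideal of $\mathcal W$.

It remains to see that this ideal is $I$. Its elements vanish at $(x,e^{b(x)},f(p(x)))$ for all algebraic $x$, hence for all $x\in X(\mathbb C)$ by continuity. Conversely, an element of $I$ vanishes on every $\mathcal W_{u_x}$ by (3.2.2). These fibers are dense in $\mathcal W$ by 3.2.1. This proves Theorem 1. ∎

## 4. The transcendence degree over $\overline{\mathbb Q}$

### 4.1. A lemma on tori

The weak Zilber–Pink theorem [Zi], [BMZ], [Ki] is the following statement. Given an algebraic family of irreducible subvarieties $\Phi$ of a complex torus $\mathbb T$ of positive dimension, there is a finite set of proper subtori with the following property. For every subtorus $H$ and every $w\in\mathbb T$, each component of $\Phi\cap wH$ of dimension greater than $\dim\Phi+\dim H-\dim\mathbb T$ lies in a coset of one of these subtori.

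**Lemma 4.1.1.** *Given an algebraic family of closed subsets $\Phi$ of $\mathbb T$, there is a finite set $\mathscr T$ of subtori with the following property. For every $\Phi$, every $w\in\Phi$ and every subtorus $H$, some $T\in\mathscr T$ satisfies*
$$\dim_w(\Phi\cap wH)\le\dim_w(\Phi\cap wT)+\dim(H\cap T)-\dim T .$$

*Proof.* We use induction on $\dim\mathbb T$. Suppose that the inequality fails for $T=\mathbb T$, so that $\dim\mathbb T>0$. Let $Y$ be a component of $\Phi\cap wH$ through $w$ of maximal dimension.

The irreducible components of the sets $\Phi$ have bounded degree, so they belong to an algebraic family. Apply the theorem above to a component of $\Phi$ containing $Y$. We obtain $Y\subset wT_1$, where $T_1$ belongs to a fixed finite set of proper subtori. Then $Y\subset w(H\cap T_1)^\circ$. We conclude by applying the induction hypothesis to the family $w^{-1}\Phi\cap T_1$ in $T_1$, the point $1$ and the subtorus $(H\cap T_1)^\circ$. ∎

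### 4.2. Proof of Theorem 3

Let $x\in X(\overline{\mathbb Q})$, $w=e^{b(x)}$ and $y=f(p(x))$. By (3.2.2) and 3.2.1, any given dense open subset of $\mathcal W$ contains all the points $(x,w,y)$ once $X$ is shrunk.

Let $H_x\subset\mathbb T$ be the subtorus defined by the linear relations over $\mathbb Z$ between the $b_j(x)$. By the Lindemann–Weierstrass theorem, $w$ is a generic point of $H_x$ over $\overline{\mathbb Q}$. Together with (3.2.2), this gives
$$\operatorname{trdeg}\overline{\mathbb Q}(w,y)=\dim H_x+\delta(B).\tag{4.2.1}$$

A subspace $B'\subset B$ is the space of rational characters of a quotient $\mathbb T/T$, where $T$ is a subtorus. We have
$$\dim_{\mathbb Q}B'(x)=\dim H_x-\dim(H_x\cap T).$$
Consider the projection
$$q_T:\mathcal W\to X\times\mathbb T/T\times\mathbb A^r .$$
The closure of its image has generic relative dimension $\delta(B')$ over $X\times\mathbb T/T$. After shrinking $X$ in a way that depends on $B'$, we therefore have
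$$\operatorname{trdeg}\overline{\mathbb Q}(y)\le\delta(B')+\dim_{\mathbb Q}B'(x).\tag{4.2.2}$$
Shrinking again, we may assume that the fiber of $q_T$ has the generic dimension at $(x,w,y)$, namely
$$\dim T+\delta(B)-\delta(B').\tag{4.2.3}$$

Apply 4.1.1 to the family of fibers of $\mathcal W\to X\times\mathbb A^r$, viewed as subsets of $\mathbb T$. Let $\mathscr B$ be the set of subspaces corresponding to $\mathscr T$. Shrink $X$ so that (4.2.2) and (4.2.3) hold for all of them.

Let $\Phi$ be the fiber above $(x,y)$. The set $\Phi\cap H_x$ is defined over $\overline{\mathbb Q}(y)$ and contains $w$. Moreover, $\Phi\cap wT$ is the fiber of $q_T$ through $(x,w,y)$. Hence, for some $T\in\mathscr T$,
$$\operatorname{trdeg}_{\overline{\mathbb Q}(y)}\overline{\mathbb Q}(w,y)\le\dim_w(\Phi\cap H_x)\le\delta(B)-\delta(B')+\dim(H_x\cap T).$$
Subtracting this from (4.2.1) shows that (4.2.2) is an equality for the corresponding $B'$. ∎

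### 4.3. Proof of Theorem 2

Let $\mathcal A$ be the set in question, and let $V$ be an irreducible component of its Zariski closure. Apply Theorem 3 to $f$ and $V$. Shrink $X$ so that each nonzero $B'\in\mathscr B$ contains an invertible function.

The open set $p(X)$ meets $\mathcal A$. At a point $x$ above $\mathcal A$, the minimum in Theorem 3 is $0$. It can be attained only at $B'=0$, so $\delta(0)=0$. Thus $f$ is algebraic on $V$: there is a nonzero $P\in\mathcal O(V)[Y]$ with $P(z,f(z))=0$ on $V(\mathbb C)$.

We must show that every $\alpha\in V(\overline{\mathbb Q})$ lies in $\mathcal A$. We may assume $\dim V>0$. Choose an irreducible curve in $V$ through $\alpha$ on which $P$ does not vanish identically, and a point above $\alpha$ on its normalization. Divide $P$ by the largest possible power of a local parameter at this point, and evaluate there. We obtain a nonzero polynomial over $\overline{\mathbb Q}$ which vanishes at $f(\alpha)$. ∎

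### 4.4. The case of a differential system

Suppose that $V=\mathbb A^n$ and that the field $\overline{\mathbb Q}(z,f)$ is stable under the partial derivatives. This holds when $f$ satisfies a first order linear system with rational coefficients. Let $\rho$ be the transcendence degree of this field over $\overline{\mathbb Q}(z)$.

Let $B_f$ be the $\mathbb Q$-vector space of algebraic functions $b$ of $z$, homogeneous of degree $1$, such that $e^b$ is algebraic over $\overline{\mathbb Q}(z,f)$. Its dimension is at most $\rho$.

**Corollary 4.4.1.** *For every $\alpha\in\overline{\mathbb Q}{}^n$ outside a hypersurface,*
$$\operatorname{trdeg}\overline{\mathbb Q}(f(\alpha))=\rho-\dim_{\mathbb Q}B_f+\dim_{\mathbb Q}B_f(\alpha).$$
*The algebraic points at which the transcendence degree is less than $\rho$ are Zariski dense if and only if two elements of $B_f$ have a nonconstant ratio.*

*Proof.* After refining $S$, we may choose the $\lambda_j$ of Section 3 so that $B_f\subset B$. We work in the partial differential field $K((t))$, whose field of constants is $\overline{\mathbb Q}$. By Kolchin's theorem [Ko], if some of the $e^b$ are algebraically dependent over the differential subfield $K(t,f\circ\pi)$, then a nontrivial monomial in them belongs to that subfield. It follows that
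$$\delta(B')=\rho-\dim(B'\cap B_f)$$
for every $B'\subset B$. Consequently
$$\delta(B')+\dim B'(x)\ \ge\ \rho-\dim\{b\in B_f:b(x)=0\},$$
with equality for $B'=B_f$. The formula follows from Theorem 3 and from (4.2.2) applied to $B_f$.

If all ratios of nonzero elements of $B_f$ are constant, then evaluation is injective on $B_f$ outside a hypersurface. If some ratio $b/b'$ is nonconstant, then it takes rational values at a Zariski dense set of algebraic points, and evaluation is not injective at these points. ∎
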